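\documentclass[12pt,a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\renewcommand{\O}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Af}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\MF}{\mathfrak{MF}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\Hdg}{\mathrm{Hdg}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\spe}{\mathrm{sp}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\mot}{\mathrm{mot}}
\newcommand{\cdh}{\mathrm{cdh}}
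\newcommand{\DB}{\underline{\Omega}}

\title{The Image of the Chern Character for Matrix Factorizations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We give a criterion for a Hodge class of an isolated complex hypersurface singularity, in an even number of variables, to be a rational combination of Chern characters of matrix factorizations. The criterion involves only the reduced exceptional divisor of a resolution. It implies the variational Hodge conjecture for all deformations of positive weight, in any dimension and with no semiregularity hypothesis. It follows that the Hodge conjecture for matrix factorizations of semi-quasihomogeneous potentials is equivalent to the classical conjecture for smooth hypersurfaces. We also prove the former unconditionally for every rational singularity in six variables.
\end{abstract}

\maketitle
\tableofcontents

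\section{Introduction}\label{section:intro}

Platt in \cite{Platt} gives an explicit formula for the Chern character of a matrix factorization of a potential $w$ on a smooth variety. Such a formula computes the class of a factorization that one already has. It leaves open the question of which classes occur. The expected answer is a Hodge conjecture. The periodic cyclic homology of a DG-category carries a Hodge filtration and a rational subspace \cite{KKP,Blanc}, and Chern characters should span the rational classes in the appropriate step of the filtration.

We treat this question for an isolated singularity in $2p+2$ variables, where it can be put in classical terms. A matrix factorization gives a vector bundle on the link $L$ of the singularity, and the Chern characters of these bundles span a subspace $\Alg(w)\subset H^{2p}(L,\QQ)$. It lies in the subspace $\Hdg(w)$ of classes which, on a punctured neighborhood of the singular point, come from holomorphic forms of degree at least $p$. We call the equality
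\[\Alg(w)=\Hdg(w)\]
the \emph{Hodge conjecture for $w$}. It implies the categorical conjecture (proposition \ref{prop:categorical}). Brown and Walker \cite{BW:Hodge} proved that for homogeneous $w$ the categorical conjecture is equivalent to the Hodge conjecture for the projective hypersurface $w=0$. In that case cycles on the singularity are obtained by taking cones. For other potentials there are no cones to take, and the difficulty is to produce any cycles at all.

Suppose for instance that $w=w_0+(\text{terms of higher weight})$, where $w_0$ is quasihomogeneous with an isolated singularity. The links of $w$ and $w_0$ have the same cohomology, but a factorization of $w_0$ need not deform to one of $w$. We prove (theorem \ref{thm:variational}) that for rational classes the Hodge condition is the only obstruction:
\[\Alg(w)=\Alg(w_0)\cap\Hdg(w).\]
This is Grothendieck's variational Hodge conjecture for deformations of positive weight, and it holds unconditionally in every dimension. Consequently the Hodge conjecture for all such $w$ is equivalent to the classical conjecture for smooth hypersurfaces (theorem \ref{thm:equivalence}). It is true, for example, when $w_0$ is a Fermat polynomial of prime degree. Without any assumption on weights, we prove the Hodge conjecture for every rational singularity in six variables (theorem \ref{thm:rational}). Six is the first number of variables in which the cycles are not divisors.

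All of this comes from one criterion, theorem \ref{thm:criterion}: a Hodge class lies in $\Alg(w)$ if and only if it comes from the motivic cohomology of the \emph{reduced} exceptional divisor of a resolution. We do not prove the conjecture for arbitrary $w$, even assuming the classical one (see remark \ref{rmk:limits}). Nor does the proof exhibit the factorizations or bound their size.

For projective families, the variational conjecture is known for semiregular cycles and sheaves \cite{Bloch,BF}. Bloch, Esnault and Kerz \cite{BEK} and Morrow \cite{Morrow} showed, under hypotheses on the ground field or on the fibre, that the Hodge condition allows one to lift a $K$-theory class to all infinitesimal neighborhoods of a fibre. What is missing there is algebraization. Our observation is that at an isolated singularity the obstruction to algebraization lies in $K_{-1}$ of a henselian local ring, which vanishes by a theorem of Drinfeld. The infinitesimal step uses the comparison of $K$-theory with cyclic homology from \cite{CHSW}, in the motivic form given by Elmanto and Morrow \cite{EM}. For recent work relating negative $K$-groups, motivic cohomology and Hodge theory, see \cite{BPS}. The comparison involves differential forms over $\QQ$, and we show that for a hypersurface these add no obstruction. The result in six variables is a local analog of the theorem of Conte and Murre on uniruled fourfolds \cite{CM}. Its geometric input, lemma \ref{lem:zerocycles}, is essentially due to de Fernex, Koll\'ar and Xu \cite{dFKX} and Burke \cite{Burke}.

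Here is the plan. Section \ref{section:MF} is background. In section \ref{section:hodge} we compare our Hodge classes with those of Steenbrink and with the categorical ones. Section \ref{section:motivic} proves the criterion. Sections \ref{section:sqh} and \ref{section:rational}, which are independent of each other, apply it.

Varieties are over $\CC$, and singular cohomology has rational coefficients unless we say otherwise. We suppress powers of $2\pi i$. Complexes are graded cohomologically, and $\Omega^{<p}$ is the quotient of the de Rham complex by the forms of degree at least $p$. Forms are taken over $\CC$ unless a base is shown. If $F$ is a presheaf of complexes and $Z\subset T$ is closed, then $F_Z(T)$ is the fibre of $F(T)\to F(T\setminus Z)$. A Hodge class on a projective, possibly singular, variety $E$ is an element of $H^{2p}(E)\cap F^p$.

\section{Matrix Factorizations}\label{section:MF}

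Fix $p\geq1$ and put $d=2p+1$ and $n=2p+2$. Let $X$ be a smooth affine variety of dimension $n$, and let $w$ be a function on $X$ whose zero scheme $V$ has exactly one singular point $o$. By finite determinacy, every isolated hypersurface singularity in $n$ variables arises this way. We write $R$ for the henselization of $\O_{V,o}$ and $U=\Spec R\setminus\{o\}$.

A \emph{matrix factorization} $\E$ is a pair of finite free modules over the henselization of $\O_{X,o}$, with maps $e_1:\E_1\to\E_0$ and $e_0:\E_0\to\E_1$ whose two composites are multiplication by $w$. These form a DG-category $\MF(w)$. The cokernel of $e_1$ is a maximal Cohen--Macaulay $R$-module, and every such module is obtained in this way \cite{Eisenbud}. The category $\MF(w)$ is the idempotent completion of the singularity category of $V$, that is, of the category of global matrix factorizations of $(X,w)$. One gets the same category from convergent or formal power series \cite{Elkik,Dyc,Orlov}.

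Let $B$ be the intersection of $V^{\an}$ with a small open ball about $o$, and let $B^\circ=B\setminus\{o\}$. Then $B$ is Stein and contractible, and $B^\circ$ retracts onto the link $L$. The link is a $(2p-1)$-connected closed manifold of dimension $4p+1$ \cite{Milnor}. Its reduced cohomology in even degrees is therefore just
\[H^{2p}(L)=H^d_o(V^{\an}).\]
A vector bundle or a cycle on $U$ is defined on some punctured \'etale neighborhood of $o$, and hence on $B^\circ$ if the ball is small enough.

\begin{dfn}
For a matrix factorization $\E$, let $ch^L(\E)\in H^{2p}(L)$ be the $p$-th Chern character of the bundle $\mathrm{coker}(e_1)|_{B^\circ}$. We denote by $\Alg(w)$ the rational span of these classes.
\end{dfn}

\begin{lem}\label{lem:cycles}
$\Alg(w)$ is the image of the cycle class map $CH^p(U)_\QQ\to H^{2p}(L)$.
\end{lem}
\begin{proof}
A vector bundle on $U$ extends to a finite $R$-module, whose $d$-th syzygy is maximal Cohen--Macaulay. So the bundles $\mathrm{coker}(e_1)|_U$ generate $K_0(U)$. Since $U$ is a limit of smooth varieties, $ch_p:K_0(U)_\QQ\to CH^p(U)_\QQ$ is onto.
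\end{proof}

Let $\pi:Y\to V$ be proper and an isomorphism away from $o$, with reduced fibre $E$ over $o$. We call $\pi$ a \emph{modification}. We call it a \emph{log resolution} if moreover $\pi$ is projective, $Y$ is smooth and $E$ is a simple normal crossing divisor. For any modification $\pi^{-1}(B)$ retracts onto $E$, so that we have a map
\[\spe:H^{2p}(E)=H^{2p}(\pi^{-1}B)\longrightarrow H^{2p}(B^\circ)=H^{2p}(L).\]

\section{Hodge Classes}\label{section:hodge}

The inclusion of the constants into the holomorphic de Rham complex induces
\[\delta:H^{2p}(L,\CC)\longrightarrow \HH^{2p}(B^\circ,\Omega^{<p})=\HH^d_o(V^{\an},\Omega^{<p}_{V^{\an}}).\]
The equality holds because $B$ is Stein.

\begin{dfn}
The space of \emph{Hodge classes} of $w$ is $\Hdg(w)=H^{2p}(L,\QQ)\cap\ker\delta$.
\end{dfn}

A closed form of type $(p,p)$ on $B^\circ$ is killed by $\delta$. Thus $\Alg(w)\subset\Hdg(w)$, by Chern--Weil theory.

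We need three results of Steenbrink \cite{St:MHS,St:Van} about a log resolution $(Y,E)$.
\begin{enumerate}
\item[(S1)] $R^q\pi_*\Omega^j_Y(\log E)(-E)=0$ for $j+q>d$. By duality, $H^q_E(Y,\Omega^j_Y(\log E))=0$ for $j+q<d$. The latter is a bound on the depth of $R\pi_*\Omega_Y^j(\log E)$, so it also holds analytically.
\item[(S2)] $H^k(L,\CC)=\HH^k(E,\Omega_Y^\bullet(\log E)|_E)$. The filtration by degree of forms induces the Hodge filtration of the link, and its spectral sequence degenerates at $E_1$.
\item[(S3)] For $k<d$ the sequence of mixed Hodge structures
\[0\to H^k_E(Y)\to H^k(E)\to H^k(L)\to0\]
is exact, and its first term is pure of weight $k$.
\end{enumerate}

\begin{lem}\label{lem:lift}
Let $(Y,E)$ be a log resolution. Every $\gamma\in\Hdg(w)$ equals $\spe(\xi)$ for some Hodge class $\xi$ on $E$.
\end{lem}
\begin{proof}
The map $\delta$ factors as
\[\HH^{2p}(\pi^{-1}B,\Omega^\bullet(\log E))\to\HH^{2p}(\pi^{-1}B,\Omega^{<p}(\log E))\to\HH^{2p}(B^\circ,\Omega^{<p}).\]
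The second arrow is injective by (S1), so the first one kills $\gamma$. Restricting to $E$ and using (S2), we find that $\gamma\in F^pH^{2p}(L,\CC)$.

The weights of $H^{2p}(E)$ are at most $2p$, and $\mathrm{Gr}^W_{2p}H^{2p}(E)$ is polarizable. By (S3), $H^{2p}_E(Y)$ embeds in this quotient, necessarily as a direct summand. Hence the sequence (S3) splits as a sequence of mixed Hodge structures. We take for $\xi$ the image of $\gamma$ under a section.
\end{proof}

The next lemma is where we use that $V$ is a hypersurface. We write $L\Omega^j_V$ for the derived exterior powers of the cotangent complex, and $\DB^j_V$ for the Du Bois complexes.

\begin{lem}\label{lem:depth}
Let $0\le j<p$.
\begin{enumerate}
\item The map $L\Omega^j_V\to\Omega_V^j$ is a quasi-isomorphism, and $H^q_o(V,\Omega^j_V)=0$ for $j+q<d$.
\item $\HH^q_o(V,\DB^j_V)=0$ for $j+q<d$.
\item The map $\HH^d_o(V,\Omega_V^{<p})\to\HH^d_o(V^{\an},\Omega_{V^{\an}}^{<p})$ is injective.
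\end{enumerate}
\end{lem}
\begin{proof}
(1) $L\Omega^j_V$ is the complex of locally free sheaves
\[\O_V\xrightarrow{dw\wedge}\Omega^1_X|_V\xrightarrow{dw\wedge}\cdots\xrightarrow{dw\wedge}\Omega^j_X|_V\]
in degrees $-j,\dots,0$. As $\O_{V,o}$ has depth $d$, its local cohomology vanishes below degree $d-j$. Its cohomology sheaves in negative degrees are supported at $o$. The lowest nonzero one would be a local cohomology group in negative degree, so there are none.

(2) The standard description of the Du Bois complex of an isolated singularity gives a triangle
\[\DB^j_V\to R\pi_*\Omega^j_Y(\log E)\oplus\Omega^j_{\{o\}}\to R\Gamma(E,\Omega^j_Y(\log E)|_E).\]
For $j+q<d$, (S1) and (S2) then identify $\HH^q_o(V,\DB^j_V)$ with $\mathrm{Gr}_F^j\widetilde H^{j+q-1}(L,\CC)$. This is zero because $L$ is $(2p-1)$-connected.

(3) By (1), near $o$ the sheaf $\Omega^j_V$ has a free $\O_X$-resolution of length $j+1$, with last term $\O_X^r$, say. In both the algebraic and the analytic setting, it follows that $H^q_o(\Omega^j_V)$ vanishes for $q<d-j$ and embeds in $H^n_o(\O_X)^r$ for $q=d-j$. Laurent expansion shows that $H^n_o(\O_X)\to H^n_o(\O_{X^{\an}})$ is injective. So each graded piece $\Omega^j_V[-j]$ of $\Omega_V^{<p}$ has no local cohomology below degree $d$, and its comparison map is injective in degree $d$. Both properties pass to extensions.
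\end{proof}

We also recall the comparison between de Rham and singular cohomology on $V$. The Hodge-completed derived de Rham complex $\widehat{L\Omega}_V$ is quasi-isomorphic to the completion of $\Omega_X^\bullet$ along $V$ \cite{Bhatt}. The analytic version of that completion resolves the constant sheaf and has the same hypercohomology \cite{Hartshorne}. All of these complexes map compatibly to $\Omega^\bullet_{V^{\an}}$. Thus $\HH^d_o(V,\widehat{L\Omega}_V)=H^{2p}(L,\CC)$, and under this identification $\delta$ is the composite
\begin{equation}\label{eqn:delta}
\HH^d_o(V,\widehat{L\Omega}_V)\to\HH^d_o(V,\Omega^{<p}_V)\to\HH^d_o(V^{\an},\Omega^{<p}_{V^{\an}}).
\end{equation}

The following proposition connects our formulation with that of \cite{BW:Hodge}. It is not used in the later proofs. Here $\MF(w)$ is regarded as a $\mathbb Z$-graded category over $\CC$, and $K^{top}$ is Blanc's topological $K$-theory.

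\begin{prop}\label{prop:categorical}
Suppose $\Alg(w)=\Hdg(w)$. Let $\alpha\in HP_0(\MF(w))$ lie both in the image of $K_0^{top}(\MF(w))_\QQ$ and in the image of $HC^-_0(\MF(w))$. Then $\alpha$ is a rational combination of Chern characters of matrix factorizations.
\end{prop}
\begin{proof}
The sequence $\Perf_o(V)\to D^b_o(V)\to\MF(w)$ is exact up to direct summands \cite{Orlov}. It gives compatible boundary maps $\partial$ in $K$, $K^{top}$, $HC^-$ and $HP$. By \cite[Proposition 4.32]{Blanc} and localization,
\[K^{top}_{-1}(\Perf_oV)_\QQ=H_o^{\mathrm{odd}}(V^{\an})=H^{2p}(L),\qquad HP_{-1}(\Perf_oV)=H^{2p}(L,\CC).\]
In $K$-theory, $\partial[\E]$ is up to sign the boundary of $[\mathrm{coker}(e_1)|_U]\in K_0(U)$. Hence $\partial\, ch(\E)=\pm ch^L(\E)$.

By d\'evissage \cite{BW:Dev}, $HP_0(D^b_oV)$ is spanned by the class of the residue field. A nonzero multiple of this class comes from $\Perf_o(V)$, namely from the Koszul complex on a system of parameters. So $\partial$ is injective on $HP_0(\MF(w))$.

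The class $\partial\alpha$ is rational and lifts to $HC^-_{-1}(\Perf_oV)$. The Hochschild--Kostant--Rosenberg map sends the negative cyclic complex to $\prod_i\Omega_V^{\geq i}[2i]$, so $\delta(\partial\alpha)=0$ by \eqref{eqn:delta}. Therefore $\partial\alpha\in\Hdg(w)=\Alg(w)$, and the injectivity of $\partial$ finishes the proof.
\end{proof}

\section{Motivic Cohomology and the Chern Character}\label{section:motivic}

We use two motivic cohomology theories for singular schemes, $\QQ(p)^{\mot}\to\QQ(p)^{\Af}$. The facts we need are the following, from \cite[\S1]{EM}.
\begin{enumerate}
\item[(M1)] Both are Nisnevich sheaves on quasi-compact quasi-separated $\QQ$-schemes, and both take cofiltered limits with affine transition maps to colimits. On smooth varieties both are classical motivic cohomology. In particular their $H^{2p}$ is then $CH^p_\QQ$.
\item[(M2)] $\QQ(p)^{\Af}$ is a cdh sheaf. For a variety $T$ its cohomology is $\Hom(M(T),\QQ(p)[i])$, computed in Voevodsky's category of motives.
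\item[(M3)] $H^i(\QQ(p)^{\mot}(T))$ is an Adams eigenspace of $K_{2p-i}(T)_\QQ$.
\item[(M4)] There is a cycle map $\QQ(p)^{\Af}\to R\Gamma_{\cdh}(-,\widehat{L\Omega}^{\geq p}_{/\QQ})$, and $\QQ(p)^{\mot}$ is its pullback along $R\Gamma(-,\widehat{L\Omega}^{\geq p}_{/\QQ})\to R\Gamma_{\cdh}(-,\widehat{L\Omega}^{\geq p}_{/\QQ})$. Since $\widehat{L\Omega}_{/\QQ}$ itself satisfies cdh descent, this yields a fibre sequence
\[\QQ(p)^{\mot}\to\QQ(p)^{\Af}\to C,\qquad C=\mathrm{fib}\bigl(R\Gamma(-,L\Omega^{<p}_{/\QQ})\to R\Gamma_{\cdh}(-,\Omega^{<p}_{/\QQ})\bigr).\]
\end{enumerate}
By construction, the composite $\QQ(p)^{\Af}\to C\to R\Gamma(-,L\Omega^{<p}_{/\QQ})$ is, up to sign, the cycle map to $\widehat{L\Omega}_{/\QQ}$ followed by truncation. The cycle map is the weight $p$ part of the Chern character from homotopy $K$-theory to periodic cyclic homology. So on complex varieties, after passing to forms over $\CC$, it agrees with the Betti class, which we denote by $\cl$ (see \cite[Proposition 4.32]{Blanc}).

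\begin{lem}\label{lem:obstruction}
Let $\eta\in H^d(\QQ(p)^{\Af}_o(V))$. If $\cl(\eta)\in H^d_o(V^{\an})=H^{2p}(L)$ lies in $\Hdg(w)$, then $\eta$ lifts to $H^d(\QQ(p)^{\mot}_o(V))$.
\end{lem}
\begin{proof}
We must show that the image of $\eta$ in $H^d(C_o(V))$ is zero. Consider the maps
\[H^d(C_o(V))\xrightarrow{\ a\ }\HH^d_o(V,L\Omega^{<p}_{V/\QQ})\xrightarrow{\ b\ }\HH^d_o(V,\Omega^{<p}_V)\xrightarrow{\ c\ }\HH^d_o(V^{\an},\Omega^{<p}_{V^{\an}}).\]
By \eqref{eqn:delta} and the remarks above, $cba$ sends the image of $\eta$ to $\pm\delta(\cl\,\eta)=0$. So it is enough to prove that the three maps are injective. For $c$ this is lemma \ref{lem:depth}(3).

The transitivity triangle of the cotangent complex for $V\to\Spec\CC\to\Spec\QQ$ gives $L\Omega^{<p}_{V/\QQ}$ a finite filtration with graded pieces
\[\Omega^i_{\CC/\QQ}\otimes_\CC L\Omega^j_V[-i-j],\qquad i+j<p.\]
The cdh sheafification has the corresponding filtration with $\DB^j_V$ in place of $L\Omega_V^j$. Here we use that the cdh cohomology of $\Omega^j$ is the cohomology of $\DB^j$ \cite{HJ}, and that it commutes with direct sums. By parts (1) and (2) of lemma \ref{lem:depth}, in either filtration the piece indexed by $(i,j)$ has local cohomology at $o$ only in degrees at least $d+i$.

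In particular the cdh complex has no local cohomology in degree $d-1$, so $a$ is injective. The fibre of $L\Omega^{<p}_{V/\QQ}\to L\Omega^{<p}_V\simeq\Omega^{<p}_V$ is made of the pieces with $i\geq1$. It has no local cohomology in degree $d$, so $b$ is injective.
\end{proof}

\begin{dfn}
Let $E$ be a proper variety. A class in $H^{2p}(E)$ is \emph{motivic} if it lies in the image of $\cl:H^{2p}(\QQ(p)^{\Af}(E))\to H^{2p}(E)$. For smooth $E$ this means that it is the class of a cycle with rational coefficients.
\end{dfn}

\begin{thm}\label{thm:criterion}
Let $Y\to V$ be a modification with reduced fibre $E$, and let $\xi\in H^{2p}(E)$ be motivic. If $\spe(\xi)\in\Hdg(w)$, then $\spe(\xi)\in\Alg(w)$. If $Y$ is smooth, then
\[\Alg(w)=\Hdg(w)\cap\{\spe(\xi):\xi\in H^{2p}(E)\text{ motivic}\}.\]
\end{thm}
\begin{proof}
Let $F$ be a cdh sheaf. Descent for the modification, together with $Y\setminus E=V\setminus\{o\}$, gives a fibre sequence
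\[F_o(V)\to F_E(Y)\oplus F(o)\to F(E).\]
So we have a boundary map $\partial:H^{2p}(F(E))\to H^d(F_o(V))$, natural in $F$. When $F$ is singular cohomology we may replace $V$ by $B$. Every class on $E$ then extends to $\pi^{-1}B$, and $\partial$ sends it, up to sign, to the boundary of the restriction of this extension to $B^\circ$. That is, $\partial=\pm\spe$.

Write $\xi=\cl(\tilde\xi)$ and put $\eta=\partial\tilde\xi\in H^d(\QQ(p)_o^{\Af}(V))$. Then $\cl(\eta)=\pm\spe(\xi)$. By lemma \ref{lem:obstruction}, $\eta$ lifts to a class $\eta'$ in
\[H^d(\QQ(p)_o^{\mot}(V))=H^d(\QQ(p)_o^{\mot}(\Spec R)),\]
where the equality follows from (M1). Now consider the exact sequence
\[CH^p(U)_\QQ\to H^{2p+1}(\QQ(p)^{\mot}_o(\Spec R))\to H^{2p+1}(\QQ(p)^{\mot}(\Spec R)).\]
By (M3) its last term is contained in $K_{-1}(R)_\QQ$. By Drinfeld's theorem \cite[Theorem 3.7]{Drinfeld}, $K_{-1}$ of a henselian local ring is zero. Hence $\eta'$ is the boundary of a cycle $z$ on $U$. By (M1) this already holds on some \'etale neighborhood of $o$, where we may apply $\cl$. We find that the class of $z$ in $H^{2p}(L)$ is $\pm\spe(\xi)$. By lemma \ref{lem:cycles}, this proves the first statement.

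For the second, take a cycle on a punctured \'etale neighborhood $V'\setminus\{o\}$. Its closure in the smooth variety $Y\times_VV'$ has a class in motivic cohomology. Restricting this class to $E$ gives a motivic $\xi$ such that $\spe(\xi)$ is the class of the cycle.
\end{proof}

\begin{rmk}\label{rmk:limits}
By lemma \ref{lem:lift}, the Hodge conjecture for $w$ holds as soon as every Hodge class of degree $2p$ on the exceptional divisor of some log resolution is motivic. For general singular varieties this fails, by an example of Bloch \cite[Appendix A]{Jannsen}. The reason is that cycles on the components must agree on the intersections up to rational equivalence, and not just in cohomology. This is why the theorem does not by itself reduce the case of arbitrary $w$ to the classical conjecture.
\end{rmk}

\section{Semi-quasihomogeneous Potentials}\label{section:sqh}

Give the coordinates $x_1,\dots,x_n$ positive integer weights $a_1,\dots,a_n$. In this section $w$ is a polynomial whose part of lowest weight, $w_0$, has an isolated singularity at the origin. Let $m$ be the weight of $w_0$. The singularity of $w$ at the origin is then isolated as well, and we take $X$ to be a suitable affine neighborhood of it. Let $Z$ be the hypersurface $w_0=0$ in $\PP(a_1,\dots,a_n)$, and let $h$ be its hyperplane class. We write $L_w$ for the link of $w$.

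The weighted blow-up $Y\to V$ is a modification with fibre $Z$. Near $Z$ it is the quotient by $\mathbb G_m$ of the hypersurface
\[t^{-m}w(t^{a_1}x_1,\dots,t^{a_n}x_n)=0\quad\text{in}\quad(\Af^n\setminus0)\times\Af^1.\]
This hypersurface and its divisor $t=0$ are smooth along $t=0$. So $Y$ and $Z$ are rational homology manifolds. If all the weights are $1$, then $Y$ is a log resolution.

\begin{lem}\label{lem:gysin}
The map $\spe_w:H^{2p}(Z)\to H^{2p}(L_w)$ is onto, with kernel $\QQ h^p$.
\end{lem}
\begin{proof}
In the Gysin sequence $H^{2p-2}(Z)\to H^{2p}(Z)\to H^{2p}(L_w)\to H^{2p-1}(Z)$, the first map is multiplication by a nonzero multiple of $h$. By the Lefschetz theorem the two outer groups are $\QQ h^{p-1}$ and $0$.
\end{proof}

The lemma also applies to $w_0$. From now on we use it to identify $H^{2p}(L_w)$ with $H^{2p}(L_{w_0})$.

Call $g=(g_1,\dots,g_n):\Af^n\to\Af^n$ \emph{admissible} if each $g_i$ is a form of ordinary degree $a_i$, the $g_i$ have no common zero but the origin, and $w_0\circ g$ defines a smooth hypersurface $Z_g\subset\PP^{n-1}$. In this case $w\circ g$ is semi-quasihomogeneous with all weights $1$ and with lowest part $w_0\circ g$.

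\begin{lem}\label{lem:pullback}
Admissible maps exist. If $g$ is admissible, then $g^*:H^{2p}(L_w)\to H^{2p}(L_{w\circ g})$ has the following properties.
\begin{enumerate}
\item Under our identifications it agrees with $g^*:H^{2p}(L_{w_0})\to H^{2p}(L_{w_0\circ g})$.
\item It sends $\Hdg(w)$ into $\Hdg(w\circ g)$.
\item A class $\gamma$ lies in $\Alg(w)$ if and only if $g^*\gamma$ lies in $\Alg(w\circ g)$.
\end{enumerate}
\end{lem}
\begin{proof}
General forms $g_i$ have no common zero in $\PP^{n-1}$. Fix a point $y$ in an affine chart of $\PP^{n-1}$. The values and first derivatives of the $g_i$ at $y$ can be prescribed freely. If $g(y)\neq0$ then $dw_0\neq0$ at $g(y)$, so the equations
\[w_0(g(y))=0,\qquad\sum_i\partial_iw_0(g(y))\,dg_i(y)=0\]
impose $n$ independent conditions on $g$. As $y$ varies in a space of dimension $n-1$, a general $g$ is admissible.

The map $(y,t)\mapsto(g(y),t)$ lifts $g$ to the blow-ups, and the induced map $Z_g\to Z$ does not depend on $w-w_0$. This gives (1). Statement (2) is the naturality of $\delta$. Finally, $g$ induces a finite flat map between the smooth punctured neighborhoods. Cycles can be pulled back and pushed forward along it, and $g_*g^*$ is multiplication by the degree. So (3) follows from lemma \ref{lem:cycles}.
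\end{proof}

\begin{thm}\label{thm:variational}
For every semi-quasihomogeneous $w$ with lowest part $w_0$ we have
\[\Alg(w)=\Alg(w_0)\cap\Hdg(w).\]
\end{thm}
\begin{proof}
Suppose first that all the weights are $1$. Let $A\subset H^{2p}(Z)$ be the span of the algebraic cycles on the smooth hypersurface $Z$. Theorem \ref{thm:criterion} gives
\[\Alg(w)=\spe_w(A)\cap\Hdg(w)\quad\text{and}\quad\Alg(w_0)\subset\spe_{w_0}(A).\]
The inclusion is an equality, because we can take the cone over a cycle on $Z$. This proves the theorem in this case.

In general choose an admissible $g$, and let $\gamma\in\Hdg(w)$. Then $g^*\gamma\in\Hdg(w\circ g)$. By lemma \ref{lem:pullback} and the case just treated,
\[\gamma\in\Alg(w)\iff g^*\gamma\in\Alg(w\circ g)\iff g^*\gamma\in\Alg(w_0\circ g)\iff\gamma\in\Alg(w_0).\qedhere\]
\end{proof}

\begin{thm}\label{thm:equivalence}
If the Hodge conjecture holds for $Z_g$ for one admissible $g$, then $\Alg(w)=\Hdg(w)$ for every $w$ with lowest part $w_0$. For each $p$, the following are equivalent.
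\begin{enumerate}
\item The Hodge conjecture holds for all smooth hypersurfaces in $\PP^{2p+1}$.
\item $\Alg(w)=\Hdg(w)$ for all semi-quasihomogeneous $w$ in $2p+2$ variables.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\gamma\in\Hdg(w)$. By lemmas \ref{lem:pullback} and \ref{lem:lift}, $g^*\gamma=\spe(\xi)$ for a Hodge class $\xi$ on $Z_g$. If $\xi$ is algebraic, then theorem \ref{thm:criterion} shows that $g^*\gamma\in\Alg(w\circ g)$, and so $\gamma\in\Alg(w)$. This proves the first statement, and that (1) implies (2).

Assume (2). On a smooth hypersurface $Z=\{w_0=0\}$ only the middle degree is in question, and we may suppose $\deg w_0\geq2$. A Hodge class $\xi\in H^{2p}(Z)$ is represented by a $(p,p)$-form. Pulling this form back to the punctured cone shows that $\spe(\xi)\in\Hdg(w_0)$. So $\spe(\xi)\in\Alg(w_0)=\spe(A)$. By lemma \ref{lem:gysin}, $\xi\in A+\QQ h^p=A$.
\end{proof}

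\begin{cor}\label{cor:fermat}
Let $w_0=x_1^{m_1}+\dots+x_n^{m_n}$ with all $m_i\geq2$, and suppose that the least common multiple $m$ of the $m_i$ is prime or at most $20$. Then $\Alg(w)=\Hdg(w)$ for every $w$ with lowest part $w_0$.
\end{cor}
\begin{proof}
Take $g_i=y_i^{m/m_i}$. Then $Z_g$ is the Fermat hypersurface of degree $m$, for which the Hodge conjecture is known in these cases \cite{Shioda,Ran}.
\end{proof}

\begin{rmk}
Fermat hypersurfaces have motives of CM abelian type. So the restriction on $m$ can be dropped if one grants the Hodge conjecture for CM abelian varieties, a proof of which is announced in \cite{OAI}.
\end{rmk}

\section{Rational Singularities in Six Variables}\label{section:rational}

We now allow a reducible exceptional divisor $E=\bigcup E_i$. A \emph{stratum} of $E$ is an irreducible component of an intersection $E_{i_0}\cap\dots\cap E_{i_k}$. For a variety $W$ we write $A_0(W)$ for the group $CH_0\otimes\QQ$ of a smooth projective model of $W$. Recall that a dominant map with rationally connected general fibre induces an isomorphism on $A_0$.

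The next lemma rests on the pairing of strata that de Fernex, Koll\'ar and Xu use to collapse the dual complex \cite{dFKX}. That paired strata differ by rationally connected fibrations is shown by Burke \cite{Burke}. We include the argument in the form we need.

\begin{lem}\label{lem:zerocycles}
Suppose $V$ is klt and $\QQ$-factorial, and let $(Y,E)$ be a log resolution. Then the complex
\[C(E):\quad\cdots\to\bigoplus_{i<j}A_0(E_i\cap E_j)\to\bigoplus_iA_0(E_i)\to\QQ\to0\]
is exact. The same holds over any algebraically closed extension of $\CC$.
\end{lem}
\begin{proof}
The complex $C(E)$ makes sense for any dlt pair $(Y,E)$ with $E$ reduced and projective. Indeed, the strata are then the log canonical centers. They are normal, the pair has simple normal crossings at their generic points, and the components of a given intersection are disjoint \cite[Theorem 4.16]{Kollar}.

Write $K_Y+E=\pi^*K_V+\sum b_iE_i$, where all $b_i>0$, and run the $(K_Y+E)$-minimal model program over $V$ with scaling. It is also the program for the klt pair $(Y,E-\epsilon\sum b_iE_i)$, so it terminates \cite{BCHM}. By the negativity lemma it contracts every $E_i$. As $V$ is $\QQ$-factorial, it ends at $V$. Just before the last step the boundary is a single log Fano variety. This is rationally connected \cite{Zhang}, so the complex is exact at that stage. It remains to show that each earlier step
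\[Y\xrightarrow{\ c\ }T\xleftarrow{\ c^+\ }Y^+,\qquad Y^+\neq V,\]
preserves the homology of the complex. Here $(Y,E)$ now denotes the current dlt pair, and $Y^+=T$ if $c$ is divisorial.

First we find a $c$-ample component $D$ of $E$. Since $V$ is $\QQ$-factorial, $E^+$ is the whole fibre of $Y^+$ over $o$, and some effective divisor supported on $E^+$ is anti-ample over $V$. If the step is a flip, some component $D^+$ is therefore negative on the flipped curves, and its transform $D$ is $c$-ample. If $c$ contracts a divisor $G$, choose $D^+$ containing $c(G)$. Then $c^*D^+=D+\mu G$ with $\mu>0$, and again $D$ is $c$-ample. In both cases $D$ meets every positive dimensional fibre $c^{-1}(z)$, and $D^+$ contains the whole fibre of $c^+$ over such a point $z$.

Next, $-(K_Y+E)$ is $c$-ample. So $R^1c_*\mathcal I_S=0$ for every union $S$ of strata \cite[Theorem 8.1]{Fujino}. Consequently each fibre of $c$ meets $S$ in a connected set. In particular disjoint strata have disjoint images.

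Call a stratum \emph{contracted} if it lies in the exceptional locus of $c$. Discrepancies increase strictly over this locus, so the strata of $E^+$ are exactly the transforms of the other strata. Hence $C(E^+)$ is a subcomplex of $C(E)$, and the quotient $\overline C$ is the sum of the $A_0(W)$ over the contracted strata $W$. We now pair these off.

Let $W$ be contracted and not contained in $D$. Each fibre over $c(W)$ meets both $W$ and $D$, so by connectedness it meets $W\cap D$. Thus the images of the components of $W\cap D$ are disjoint closed sets covering $c(W)$. It follows that $W'=W\cap D$ is a single stratum, with $c(W')=c(W)$. By adjunction, the general fibres of $W$ and of $W'$ over $c(W)$ are connected dlt log Fano varieties. They are rationally connected, so $A_0(W')\to A_0(W)$ is an isomorphism.

Conversely, let $W'\subset D$ be contracted. Then $W'\ne D$, so $W'$ is a component of $W\cap D$ for a unique stratum $W\not\subset D$. Suppose $W$ were not contracted, and take $z\in c(W')$. The fibre of $c^+$ over $z$ meets $W^+$ and lies in $D^+$, so it meets a component of $W^+\cap D^+$. This component is the transform of a component $S$ of $W\cap D$ which is not contracted, and $z\in c(S)$. But $S$ and $W'$ are disjoint, a contradiction. So $W$ is contracted.

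The strata not contained in $D$ span a subcomplex of $\overline C$. We have shown that the differential, followed by projection to this subcomplex, maps the span of the remaining strata isomorphically onto it. So $\overline C$ is the cone of an isomorphism, and is exact. The argument is the same over any algebraically closed field of characteristic zero.
\end{proof}

We work in Voevodsky's category of effective geometric motives with rational coefficients. Following Bondarko, a motive has \emph{weights $\geq0$} if it is obtained by extensions and direct summands from the motives $M(P)[i]$, with $P$ smooth projective and $i\geq0$. This is equivalent to the vanishing of all maps to it from the $M(P)[i]$ with $i<0$. By Mayer--Vietoris, the motive of a projective simple normal crossing divisor has weights $\geq0$. The Lefschetz $(1,1)$ theorem extends to such motives in a standard way.

\begin{lem}\label{lem:lefschetz}
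Let $N$ be an effective motive with weights $\geq0$. Every element of $H^2(N)\cap F^1$ is the class of a map $N\to\QQ(1)[2]$.
\end{lem}
\begin{proof}
Let $R\Gamma(N)$ be the Hodge realization of $N$ in the derived category of mixed Hodge structures \cite{Huber}. We claim that
\[\Hom(N,\QQ(1)[i])\to\Hom(\QQ,R\Gamma(N)(1)[i])\]
is bijective for $i\le2$ and injective for $i=3$. Let $N=M(P)$ with $P$ connected. Both sides vanish for $i\le0$. They are $\CC^*\otimes\QQ$ for $i=1$, and $\mathrm{Pic}(P)\otimes\QQ$ for $i=2$, by the theorems of Abel and Lefschetz. The left side vanishes for $i=3$. The claim passes to $N[1]$ and to summands, and to extensions by the five lemma. So it holds for all $N$ of weights $\geq0$.

For such $N$ the weights of $H^2(N)$ are at most $2$. A rational class in $F^1$ is therefore a morphism of mixed Hodge structures $\QQ\to H^2(N)(1)$. Mixed Hodge structures have no $\mathrm{Ext}^2$, so this morphism lifts to a map $\QQ\to R\Gamma(N)(1)[2]$.
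\end{proof}

\begin{thm}\label{thm:rational}
If $w$ defines an isolated rational hypersurface singularity in six variables, then $\Alg(w)=\Hdg(w)$.
\end{thm}
\begin{proof}
Here $p=2$. A rational Gorenstein singularity is canonical. An isolated hypersurface singularity of dimension at least four is factorial, by Grothendieck's theorem. So lemma \ref{lem:zerocycles} applies to a log resolution $(Y,E)$.

Let $\widetilde M(E)$ be the reduced motive of $E$. It is a summand of $M(E)$, so it has weights $\geq0$. Its weight complex is
\[\cdots\to\bigoplus_{i<j}M(E_i\cap E_j)\to\bigoplus_iM(E_i)\to\QQ.\]
Bondarko and Sosnilo \cite{BS} prove that an effective motive has the form $N(1)[2]$, with $N$ effective, if and only if applying $CH_0\otimes\QQ$ to its weight complex over a universal domain gives an exact complex. By lemma \ref{lem:zerocycles}, therefore, $\widetilde M(E)\cong N(1)[2]$. Twisting is fully faithful, so for $i<0$ and $P$ smooth projective we have
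\[\Hom(M(P)[i],N)=\Hom(M(P)(1)[2][i],\widetilde M(E))=0.\]
Thus $N$ has weights $\geq0$.

Now $H^4(E)=H^2(N)(-1)$. By lemma \ref{lem:lefschetz}, every Hodge class in $H^4(E)$ is the class of a map $\widetilde M(E)\to\QQ(2)[4]$, that is, it is motivic. We conclude by lemma \ref{lem:lift} and theorem \ref{thm:criterion}.
\end{proof}

\begin{rmk}
For $p=1$, lemma \ref{lem:lefschetz} applies to $M(E)$ itself. This gives $\Alg(w)=\Hdg(w)$ for every isolated singularity in four variables, which is classical and also follows from the exponential sequence on $B^\circ$.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{Bhatt} B. Bhatt, Completions and derived de Rham cohomology, arXiv:1207.6193.

\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, Existence of minimal models for varieties of log general type, \emph{J. Amer. Math. Soc.} 23 (2010).

\bibitem{Blanc} A. Blanc, Topological K-theory of complex noncommutative spaces, \emph{Compos. Math.} 152 (2016).

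\bibitem{Bloch} S. Bloch, Semi-regularity and de Rham cohomology, \emph{Invent. Math.} 17 (1972).

\bibitem{BEK} S. Bloch, H. Esnault and M. Kerz, Deformation of algebraic cycle classes in characteristic zero, \emph{Algebr. Geom.} 1 (2014).

\bibitem{BS} M. Bondarko and V. Sosnilo, Detecting effectivity of motives, their weights, connectivity, and dimension via Chow-weight (co)homology, arXiv:1411.6354.

\bibitem{BW:Dev} M. Brown and M. Walker, D\'evissage for periodic cyclic homology of complete intersections, arXiv:2307.14261.

\bibitem{BW:Hodge} M. Brown and M. Walker, The Hodge structure on the singularity category of a complex hypersurface, arXiv:2407.09988.

\bibitem{BF} R.-O. Buchweitz and H. Flenner, A semiregularity map for modules and applications to deformations, \emph{Compos. Math.} 137 (2003).

\bibitem{Burke} A. Burke, The dual complex and RC-invariant functors, arXiv:2610.30608.

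\bibitem{BPS} A. Burke, M. Popa and W. Shen, Negative K-theory, motivic cohomology, and Hodge theory, arXiv:2607.12672.

\bibitem{CM} A. Conte and J. Murre, The Hodge conjecture for fourfolds admitting a covering by rational curves, \emph{Math. Ann.} 238 (1978).

\bibitem{CHSW} G. Corti\~nas, C. Haesemeyer, M. Schlichting and C. Weibel, Cyclic homology, cdh-cohomology and negative K-theory, \emph{Ann. of Math.} 167 (2008).

\bibitem{dFKX} T. de Fernex, J. Koll\'ar and C. Xu, The dual complex of singularities, \emph{Adv. Stud. Pure Math.} 74 (2017).

\bibitem{Drinfeld} V. Drinfeld, Infinite-dimensional vector bundles in algebraic geometry: an introduction, in \emph{The Unity of Mathematics}, Progr. Math. 244, 2006.

\bibitem{Dyc} T. Dyckerhoff, Compact generators in categories of matrix factorizations, \emph{Duke Math. J.} 159 (2011).

\bibitem{Eisenbud} D. Eisenbud, Homological algebra on a complete intersection, with an application to group representations, \emph{Trans. Amer. Math. Soc.} 260 (1980).

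\bibitem{Elkik} R. Elkik, Solutions d'\'equations \`a coefficients dans un anneau hens\'elien, \emph{Ann. Sci. \'Ecole Norm. Sup.} 6 (1973).

\bibitem{EM} E. Elmanto and M. Morrow, Motivic cohomology of equicharacteristic schemes, arXiv:2309.08463.

\bibitem{Fujino} O. Fujino, Fundamental theorems for the log minimal model program, \emph{Publ. Res. Inst. Math. Sci.} 47 (2011).

\bibitem{Hartshorne} R. Hartshorne, On the de Rham cohomology of algebraic varieties, \emph{Publ. Math. IH\'ES} 45 (1975).

\bibitem{Huber} A. Huber, Realization of Voevodsky's motives, \emph{J. Algebraic Geom.} 9 (2000); corrigendum, 13 (2004).

\bibitem{HJ} A. Huber and C. J\"order, Differential forms in the h-topology, \emph{Algebr. Geom.} 1 (2014).

\bibitem{Jannsen} U. Jannsen, \emph{Mixed Motives and Algebraic K-Theory}, Lecture Notes in Math. 1400, 1990.

\bibitem{KKP} L. Katzarkov, M. Kontsevich and T. Pantev, Hodge theoretic aspects of mirror symmetry, \emph{Proc. Sympos. Pure Math.} 78 (2008).

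\bibitem{Kollar} J. Koll\'ar, \emph{Singularities of the Minimal Model Program}, Cambridge University Press, 2013.

\bibitem{Milnor} J. Milnor, \emph{Singular Points of Complex Hypersurfaces}, Ann. of Math. Studies 61, 1968.

\bibitem{Morrow} M. Morrow, A case of the deformational Hodge conjecture via a pro Hochschild--Kostant--Rosenberg theorem, \emph{C. R. Math. Acad. Sci. Paris} 352 (2014).

\bibitem{OAI} OpenAI, The rational Hodge conjecture for CM abelian varieties, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{Orlov} D. Orlov, Formal completions and idempotent completions of triangulated categories of singularities, \emph{Adv. Math.} 226 (2011).

\bibitem{Platt} D. Platt, Chern character for global matrix factorizations, arXiv preprint, 2012.

\bibitem{Ran} Z. Ran, Cycles on Fermat hypersurfaces, \emph{Compos. Math.} 42 (1980/81).

\bibitem{Shioda} T. Shioda, The Hodge conjecture for Fermat varieties, \emph{Math. Ann.} 245 (1979).

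\bibitem{St:MHS} J. Steenbrink, Mixed Hodge structures associated with isolated singularities, \emph{Proc. Sympos. Pure Math.} 40, Part 2 (1983).

\bibitem{St:Van} J. Steenbrink, Vanishing theorems on singular spaces, \emph{Ast\'erisque} 130 (1985).

\bibitem{Zhang} Q. Zhang, Rational connectedness of log $\QQ$-Fano varieties, \emph{J. Reine Angew. Math.} 590 (2006).

\end{thebibliography}
\end{document}
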